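\documentclass[a4paper]{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\one{\mathbf{1}}
\def\div{{\rm div}}
\def\eps{\varepsilon}
\def\qed{\rule{0.2cm}{0.2cm}}

\begin{document}

\title{Scalar first-order conservation laws with stochastic forcing:\\ infinite volume and infinite injected power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider scalar first-order conservation laws with a non-degenerate polynomial flux on a torus of side $L$, forced by a noise which is white in time and homogeneous in space. In dimension at least two, if the covariance decays like $|x|^{-\gamma}$ for some $\gamma>1$, all the moments of the solution per unit volume are bounded by a power of $\log\min(t,L)$. The invariant measures are therefore extensive up to a logarithm. For $\gamma<1$ we determine the exact exponent of growth. The estimates do not involve the power injected by the noise. They yield function-valued stationary solutions for noises which are only distributions in space, up to the optimal singularity $|x|^{-1}$ of the covariance.
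\end{abstract}

\tableofcontents

\section{Introduction}

A stochastically forced conservation law can reach a statistical equilibrium without viscosity, because shocks remove the energy supplied by the noise. For the periodic Burgers equation this was established by E, Khanin, Mazel and Sinai \cite{EKMS}. Debussche and Vovelle \cite{DV15} replaced the Lax--Oleinik formula by an averaging lemma, and obtained invariant measures for non-convex fluxes on the torus in any dimension. Degenerate parabolic equations are treated by Chen and Pang \cite{ChenPang}, and viscous equations with a degenerate noise by Peng and Su \cite{PengSu}.
\smallskip

In infinite volume the theory rests on special structures. Stationary solutions of the Burgers equation on the line were constructed by Bakhtin, Cator and Khanin \cite{BCK} and, with viscosity, by Bakhtin and Li \cite{BakhtinLi}, Dunlap, Graham and Ryzhik \cite{DGR} and Li \cite{Li}. Drivas, Dunlap, Graham, La and Ryzhik \cite{DDGLR} allow more general fluxes in the viscous case. All these works use the Hamilton--Jacobi equation solved by a potential of the unknown. A scalar conservation law in several space dimensions has no such potential. For a homogeneous noise on $\R^N$, $N\geq 2$, we know of no earlier bound better than the growth $\sqrt t$ given by It\^o's formula, which ignores the shocks altogether.
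\medskip

The estimates of \cite{DV15} depend on two quantities. One is the size of the torus, which cuts off the low frequencies. The other is the power injected by the noise, which is the mass of the kinetic measure per unit time. The first is infinite on the whole space, and the second is infinite for the power-law forcings used in Burgers turbulence \cite{MHKZ,CY}. The aim of this article is an estimate free of both, up to a logarithm.
\medskip

Let $\T_L=(\R/L\Z)^N$, $L>0$. We study the equation
\begin{equation}\label{SCL}
du+\div(A(u))\,dt=dW,\qquad x\in\T_L,\ t>0.
\end{equation}
The flux $A\colon\R\to\R^N$ is a polynomial. We set $a=A'$, denote by $m$ the degree of $a$, and assume that
\begin{equation}\label{nd}
\xi\mapsto\beta\cdot a(\xi)\ \text{ is not constant, for every }\beta\in\R^N\setminus\{0\}.
\end{equation}
For polynomials, this is the non-degeneracy condition of Lions, Perthame and Tadmor \cite{LPT}. The model case is the multi-dimensional Burgers flux $A(u)=(u^2/2,\dots,u^{N+1}/(N+1))$.

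The noise is $W=\sum_l g_l\beta_l$, where the $\beta_l$ are independent Brownian motions. It is homogeneous and preserves the mass:
$$
\sum_l g_l(x)g_l(y)=Q(x-y),\qquad Q\in C^\infty(\T_L),\qquad \int_{\T_L}Q\,dx=0.
$$
The injected power per unit volume is $Q(0)/2$. The smoothness of $Q$ is only qualitative. Our quantitative hypotheses are of the form
\begin{equation}\tag{$Q_\gamma$}
|Q(x)|\leq D_0|x|^{-\gamma},
\end{equation}
where $|x|$ is the distance to the origin in $\T_L$. The exponent $\gamma=1$ is critical: the noise averaged at scale $\rho$ and integrated over a travel time $\rho$ has a variance of order $\rho^{1-\gamma}$. A bounded covariance which decays like $|x|^{-\gamma'}$ satisfies $(Q_\gamma)$ for all $\gamma\in(0,\gamma']$.
\medskip

Let $\bP$ be the product of the probability $\P$ and of the \emph{normalized} Lebesgue measure of the torus. We write $\bE$ for the corresponding expectation and $\|v\|_q=(\bE|v|^q)^{1/q}$. We denote by $z_\lambda$ the solution to \eqref{SCL} whose initial datum is the constant $\lambda$. By comparison, bounds on the $z_\lambda$ give bounds on every solution with a bounded initial datum.

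\begin{theorem}[Uniform bounds]\label{th:main}
Assume \eqref{nd}, and $(Q_\gamma)$ for some $\gamma\in(0,1)$. Let $q\geq1$ and $|\lambda|\leq\lambda_0$. The constants $C,\kappa$ below depend only on $A$, $q$, $\lambda_0$, $D_0$ and on the exponents $\gamma,\gamma'$. They depend neither on $L$ nor on $Q(0)$.
\begin{enumerate}
\item If $N\geq2$ and $(Q_{\gamma'})$ also holds for some $\gamma'>1$, then, for all $t\geq0$,
\begin{equation}\label{logbound}
\|z_\lambda(t)-\lambda\|_q\leq C\big(\log(2+\min(t,L))\big)^\kappa .
\end{equation}
\item If $\min(t,L)\leq1$, then
\begin{equation}\label{smallbound}
\|z_\lambda(t)-\lambda\|_q\leq C\min(t,L)^{\frac{1-\gamma}{3m+3}} .
\end{equation}
\item If $1\leq t\leq L^{1/(m+1)}$, then
\begin{equation}\label{powerbound}
\|z_\lambda(t)-\lambda\|_q\leq C\,t^{\frac{1-\gamma}{2+m\gamma}} .
\end{equation}
\end{enumerate}
Equation \eqref{SCL} has an invariant measure on the functions of mean $\lambda$. Every such measure satisfies the bounds of items 1 and 2 with $t=\infty$, under their respective hypotheses.
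\end{theorem}

The threshold $\gamma=1$ is sharp at both ends (Section~\ref{sec:opt}). At large scales, the exponent in \eqref{powerbound} is attained, so that \eqref{logbound} fails for covariances which decay like $|x|^{-\gamma}$ with $\gamma<1$. At small scales, the moments cannot all stay bounded along regularizations of a singularity $|x|^{-\gamma}$ with $\gamma>1$.
\medskip

Theorem~\ref{th:main} allows us to remove both cut-offs. A covariance with a singularity $|x|^{-\gamma}$ corresponds to a noise of spatial regularity just below $-\gamma/2$, so the next result reaches all regularities above $-1/2$. By a \emph{weak solution} we mean a pair $(u,W)$ which satisfies \eqref{SCL} in the sense of distributions, where $W$ is a Wiener process of covariance $Q$ whose future increments are independent of the past of $(u,W)$.

\begin{theorem}[Rough noise, whole space]\label{th:limit}
Assume \eqref{nd}. Let $Q$ be a locally integrable positive definite kernel, on $\T_1$ (with zero integral) or on $\R^N$, which satisfies $(Q_\gamma)$ with $\gamma\in(0,1)$. Let $Q_n$ be its smooth periodic approximations, defined in Section~\ref{sec:limit}.
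\begin{enumerate}
\item On $\T_1$, any sequence of stationary solutions of mean $\lambda$ associated with $Q_n$ is tight in $L^q_{\rm loc}(\R_+\times\T_1)$ for all $q<\infty$. Its limit points are stationary weak solutions with finite moments of all orders.
\item On $\R^N$, the solutions $z_\lambda$ associated with $Q_n$ are tight in $L^q_{\rm loc}(\R_+\times\R^N)$ for all $q<\infty$. Their limit points are homogeneous weak solutions starting from $\lambda$. For a.e.\ $t$, they obey items 1--3 of Theorem~\ref{th:main} with $L=\infty$.
\end{enumerate}
\end{theorem}

A last consequence is that a noise of diverging power may have no effect at all.

\begin{theorem}[Deterministic limit]\label{th:det}
Assume \eqref{nd} and $L=1$. Let $Q_n$ be smooth covariances with $|Q_n(x)|\leq\eps_n|x|^{-\gamma}$, where $\gamma\in(0,1)$ and $\eps_n\to0$. Let $u_n$ be the corresponding solutions with datum $u_0\in L^\infty(\T_1)$. Then, for all finite $q$ and $T$, $u_n$ converges in $L^q(\Omega\times(0,T)\times\T_1)$ to the entropy solution of the unforced equation.
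\end{theorem}

This applies for instance to a noise of correlation length $\eps$ and power $\eps^{-\theta}$, for any $\theta<1$.

\begin{remark}[What is not proved]
Power counting as in Hwa and Kardar \cite{HK} suggests that \eqref{logbound} holds with $\kappa=0$, which would give stationary solutions on $\R^N$. We have not been able to remove the logarithm. The situation resembles that of the Kuramoto--Sivashinsky equation, for which Otto \cite{Otto} proved bounds independent of the size of the system up to a logarithm. We also do not prove that the limit points in Theorem~\ref{th:limit} are unique.
\end{remark}

The kinetic measure cannot be used in the proof, since its mass in a box of side $\rho$ exceeds the hyperbolic scaling by the factor $\rho\,Q(0)$. We replace the constants in Kruzhkov's entropies by other solutions driven by the same noise. The noise then cancels, and the remaining dissipation has the hyperbolic scaling. If these solutions stay within a distance $D$ of constants during a time $t$, a discrete averaging lemma rules out oscillations of amplitude much larger than $D$ at wavelengths below $t$. Longer waves are ruled out, up to a time $T\gg t$, by Gaussian concentration and translation invariance. Thus solutions stay within $CD$ of constants during the time $T$, and they serve as entropies at the next step.

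Entropies built on particular solutions appear in the works of Rezakhanlou \cite{Rez} on particle systems, and of Audusse and Perthame \cite{AP} and Dalibard \cite{Dal} on heterogeneous fluxes. The averaging lemma follows the usual Fourier splitting, in the limiting case of Perthame and Souganidis \cite{PS}. The tails are treated in the manner of the good-$\lambda$ inequalities of Burkholder and Gundy. What we believe to be new is the iteration in time which combines these tools with concentration.
\medskip

Section~\ref{sec:sol} recalls the properties of solutions that we use. The bounds of Theorem~\ref{th:main} are proved in Section~\ref{sec:bound}. Section~\ref{sec:inv} deals with invariant measures, with Theorems~\ref{th:limit} and~\ref{th:det}, and with optimality. The averaging lemma is proved in Appendix~\ref{app}. The letters $C,c$ denote positive constants which may vary from line to line, and additional dependences are shown by subscripts.

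\section{Solutions and comparison}\label{sec:sol}

Solutions are understood in the kinetic sense of \cite{DV10,DV15}. We use the following results from these articles (see \cite[Theorem~5 and Remark~6]{DV15}).

For each datum in $L^1(\T_L)$ there is a unique solution. It has continuous trajectories in $L^1(\T_L)$ and a constant spatial mean. The $L^1$ distance between two solutions is a.s.\ non-increasing, so the transition semigroup is Feller. For bounded data, the solution is the limit of the parabolic approximation, which we take in the form
\begin{equation}\label{parab}
du^k+\div(A_k(u^k))\,dt=k^{-1}\Delta u^k\,dt+dW,\qquad A_k'=a\circ T_k .
\end{equation}
Here $T_k$ is smooth, bounded, $1$-Lipschitz and equal to the identity on $[-k,k]$. Since $A_k$ is globally Lipschitz, \eqref{parab} can be solved for every path $W\in C([0,T];C^2(\T_L))$.

The flux does not contribute to It\^o's formula for $\int|u^k-\lambda|^qdx$. Hence, for $q\geq2$, both $u^k$ and $u$ satisfy
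\begin{equation}\label{ito}
\|u(t)-\lambda\|_q\leq C_q\Big(\|u(0)-\lambda\|_q+\sqrt{Q(0)t}\Big),
\end{equation}
and $u^k\to u$ in every $L^q(\Omega\times(0,T)\times\T_L)$. Unless otherwise stated, the solutions considered below have initial data, possibly random, with finite moments of all orders.

\begin{lemma}[Kato inequality]\label{lem:kato}
Let $u,z$ be two solutions on $[s_0,\infty)$ driven by the same noise. Almost surely,
\begin{equation}\label{kato}
\partial_t(u-z)^++\div\big(\one_{u>z}(A(u)-A(z))\big)=-\nu
\end{equation}
on $(s_0,\infty)\times\T_L$, where $\nu$ is a non-negative measure of mass at most $\int(u-z)^+(s_0)dx$. In particular, $\int(u-z)^+dx$ is non-increasing.
\end{lemma}

{\bf Proof:} The noise cancels in the equation for $u^k-z^k$. The left-hand side of \eqref{kato}, written for $u^k,z^k,A_k$, is therefore at most $k^{-1}\Delta(u^k-z^k)^+$. For bounded data we let $k\to\infty$. General data are truncated, and we pass to the limit by the $L^1$-contraction and \eqref{ito}. The bound on the mass follows by testing \eqref{kato} against functions of $t$ alone. \qed
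\medskip

By uniqueness, the law of $z_\lambda$ is invariant under spatial translations. A solution started from the constant $\mu$ at time $s_0$ has the law of $z_\mu(\cdot-s_0)$.
\medskip

We will measure solutions by their tails. Fix
$$
p\geq(m+1)(N+1)+1,\qquad p>q .
$$
For $j\in\{0,m\}$, $\lambda\in\R$ and $H>0$, set
$$
S(\lambda,H)=H\Big(\frac{H}{1+|\lambda|+H}\Big)^j .
$$
The choice $j=m$ accounts for the degeneracy of the flux on short or remote intervals. The choice $j=0$ serves only for \eqref{powerbound}. We have $S(\lambda,H)\leq H$ and
\begin{equation}\label{S}
\begin{aligned}
&S(\lambda,yH)\geq\min(y,y^{m+1})\,S(\lambda,H)&&\text{for } y>0,\\
&S(\mu,H)\geq3^{-m}S(\lambda,H)&&\text{for }|\mu-\lambda|\leq2H .
\end{aligned}
\end{equation}

\begin{definition}[Tail size]
For a random function $v$, we denote by $[v]_\lambda$ the smallest $X\geq0$ such that, for both signs and all $H>0$,
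$$
\bE\big(\pm(v-\lambda)-H\big)^+\leq H\Big(\frac{X}{S(\lambda,H)}\Big)^p .
$$
We set $\delta(t)=\sup\{[z_\lambda(s)]_\lambda\,;\ \lambda\in\R,\ 0\leq s\leq t\}$.
\end{definition}

Markov's inequality and \eqref{S} give
\begin{equation}\label{tail}
\bP(|v-\lambda|>H)\leq C\big([v]_\lambda/S(\lambda,H)\big)^p .
\end{equation}
For $|\lambda|\leq\lambda_0$ we have $S(\lambda,H)\geq c\min(H,H^{j+1})$. It follows that
\begin{equation}\label{moments}
\|v-\lambda\|_q\leq C\max\big([v]_\lambda,[v]_\lambda^{1/(j+1)}\big).
\end{equation}
Conversely, $[v]_\lambda\leq\|v-\lambda\|_p$. By \eqref{ito},
\begin{equation}\label{start}
\delta(t)\leq C\sqrt{Q(0)t}.
\end{equation}
We will use \eqref{start} only to know that $\delta$ is finite and to start an induction.

\section{Uniform bound for the stochastically forced equation}\label{sec:bound}

\subsection{One step in time}

Let $k_0=2N(m+1)+1$. The core of the article is the following estimate.

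\begin{proposition}\label{prop:step}
Let $t,D>0$ satisfy $\delta(t)\leq D$. Let $K\geq1$ and $t\leq s\leq Kt$. Let $u$ be a solution of mean $\lambda$ such that $[u(r)]_\lambda\leq X<\infty$ for all $r$ in an interval $I$. Assume that one of the following holds.
\begin{enumerate}
\item[(a)] $j=m$, $I=[s-t,s]$ and $tD\geq L$.
\item[(b)] $j=m$, $u=z_\lambda$, $I=[0,s]$, $(Q_\gamma)$ holds with $0<\gamma<N$, and
$$K^{k_0}\,t\,(tD)^{-\gamma}\leq D^2.$$
\item[(c)] $j=0$, $u=z_\lambda$, $I=[0,s]$, $(Q_\gamma)$ holds with $0<\gamma<1$, and
$$K^{k_0}\,t\,\min(tD^m,L)^{-\gamma}\leq D^2.$$
\end{enumerate}
Then
\begin{equation}\label{contract}
[u(s)]_\lambda\leq\tfrac12X+\tfrac12C_0D,
\end{equation}
where $C_0\geq2$ depends only on $A,p,\gamma,D_0$. Consequently, under any of these three conditions on $(j,t,D,K)$,
\begin{equation}\label{step}
\delta(Kt)\leq C_0D .
\end{equation}
\end{proposition}

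The bound \eqref{step} follows from \eqref{contract} with $u=z_\lambda$ and $X=\delta(Kt)$, by taking the supremum over $\lambda$ and $s$. In case (b) we may assume $tD\leq L$, since (a) applies otherwise. It is enough to estimate the upper tail of $u$, because $-u$ solves an equation of the same type, with flux $-A(-\cdot)$.

Let $\eps\in(0,1)$ and $H>0$. We write
$$
S=S(\lambda,H),\qquad\varpi=(X/S)^p,\qquad J=(s-\tfrac34t,s-\tfrac14t).
$$
In Sections~\ref{sec:dec} to~\ref{sec:low} we prove that
\begin{equation}\label{goodlambda}
\frac1{|J|}\int_J\bP\big(u(r)>\lambda+2H\big)dr\leq C\eps\varpi+C_\eps(D/S)^p .
\end{equation}
This is trivial when the right-hand side exceeds $1$. We therefore assume from now on that
\begin{equation}\label{wlog}
\varpi\leq1/\eps,\qquad S\geq C_\eps D,
\end{equation}
where $C_\eps\geq1$ is as large as needed.

\subsection{Normalization and decomposition of $u$}\label{sec:dec}

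Let $\mathsf M$ be the $N\times m$ matrix of the coefficients of $\xi,\dots,\xi^m$ in the polynomial $a(\lambda+H+H\xi)-a(\lambda+H)$. By \eqref{nd} it has rank $N$. Set
$$
B=(\mathsf M\mathsf M^{T})^{1/2},\qquad b(\xi)=B^{-1}\big(a(\lambda+H+H\xi)-a(\lambda+H)\big).
$$
The polynomial $b$ is \emph{normalized}: it has degree at most $m$, $b(0)=0$, and its matrix of coefficients has orthonormal rows. We denote by $\mathcal A$ a primitive of $b$.

\begin{lemma}\label{lem:B}
The largest eigenvalue of $B$ is at least $cH^m$. If $j=m$, all the eigenvalues of $B$ are at least $cS$.
\end{lemma}

{\bf Proof:} We have $|B\beta|=|\mathsf M^T\beta|$. The last column of $\mathsf M$ is $H^m$ times the leading coefficient of $a$, which gives the first claim. The coefficients of $\xi\mapsto H\beta\cdot a'(\lambda+H+H\xi)$ are bounded by $m|B\beta|$. We evaluate this polynomial for $|\xi|\leq(1+|\lambda|+H)/H$ and use \eqref{nd}:
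$$
cH|\beta|\leq H\sup_{[-1,1]}|\beta\cdot a'|\leq C|B\beta|\Big(\frac{1+|\lambda|+H}{H}\Big)^{m}.\qquad\qed
$$

We change variables so that the time interval $(s-t,s)$ and the band of values $(\lambda+H,\lambda+2H)$ both become $(0,1)$:
\begin{equation}\label{change}
U(\tau,y)=\frac1H\Big(u\big(s-t+t\tau,\ t\tau\,a(\lambda+H)+tBy\big)-\lambda-H\Big).
\end{equation}
Then $U$ solves a forced conservation law with flux $\mathcal A$ on the torus $\T=\R^N/(tB)^{-1}L\Z^N$. We endow $\T$ with its normalized measure.

Let $f(\xi)=\min(\xi^+,1)$. Let $\varphi$ be an even, smooth probability density on $\R^{1+N}$, supported in the unit ball, and let $\varphi_\ell=\ell^{-1-N}\varphi(\cdot/\ell)$. We decompose
$$
f(U)=\big(f(U)-F\big)+F,\qquad F=\varphi_\ell*f(U).
$$
Set $\eta=\eps/96$. Since $f(U)=1$ where $U>1$, we have
\begin{equation}\label{split}
\{U>1\}\subset\{|f(U)-F|>\eta\}\cup\{F\geq1-\eta\}.
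\end{equation}
The two sets on the right are estimated separately.

\subsection{Estimate of $f(U)-F$}\label{sec:high}

The following deterministic lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Averaging with approximate levels]\label{lem:avg}
Let $\eps,\eta\in(0,1)$. There exist $n\geq4$, $\ell\in(0,1/8)$ and $C_*$, depending only on $\eps,\eta,m,N$, with the following property. Let $b=\mathcal A'$ be normalized and let $\T$ be any flat torus, with its normalized measure. Let $U,Z_0,\dots,Z_n\in L^{2m+2}((0,1)\times\T)$ satisfy
$$
\partial_\tau(U-Z_i)^++\div_y\big(\one_{U>Z_i}(\mathcal A(U)-\mathcal A(Z_i))\big)=-\nu_i,
$$
where the $\nu_i$ are measures of finite mass $\|\nu_i\|$. Set $Y=\max_i|Z_i-i/n|$. Then
\begin{multline*}
\big|\{\tfrac14<\tau<\tfrac34,\ |f(U)-\varphi_\ell*f(U)|>\eta\}\big|\\
\leq\eps\,\big|\{U>-\tfrac12\}\big|+\eps\max_i\|\nu_i\|+C_*\iint(1+Y)^{2m+2}\one_{Y>1/n}.
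\end{multline*}
\end{lemma}

This fixes $n$ and $\ell$. We take for $Z_i$ the image under \eqref{change} of the solution started at time $s-t$ from the constant $\mu_i=\lambda+H+iH/n$. By Lemma~\ref{lem:kato} and \eqref{tail},
$$
\E\max_i\|\nu_i\|\leq\bE\,U(0)^+\leq\varpi,\qquad\bP(U(\tau)>-\tfrac12)\leq C\varpi .
$$
Since $\delta(t)\leq D$, \eqref{tail} and \eqref{S} give $\bP(Y(\tau)>y)\leq C_n(D/S)^py^{-p}$ for $y\geq1/n$. As $p>2m+2$,
\begin{equation}\label{Y}
\bE\big[(1+Y(\tau))^{2m+2}\one_{Y(\tau)>1/n}\big]\leq C_n(D/S)^p .
\end{equation}
Taking the expectation in Lemma~\ref{lem:avg}, we obtain
\begin{equation}\label{high}
\int_{1/4}^{3/4}\bP\big(|f(U)-F|(\tau)>\eta\big)d\tau\leq C\eps\varpi+C_\eps(D/S)^p .
\end{equation}

\subsection{Estimate of $F$}\label{sec:low}

Fix $\tau_0\in(\frac14,\frac34)$ and $y_0\in\R^N$, and write $F$ for the random variable $F(\tau_0,y_0)$. We prove that
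\begin{equation}\label{low}
\P(F\geq1-\eta)\leq\eps\varpi+C_\eps(D/S)^p .
\end{equation}
Together with \eqref{split} and \eqref{high}, this gives \eqref{goodlambda}. We set $v=u-\lambda$. By \eqref{S}, for $r\in I$ and $y\geq1$,
\begin{equation}\label{neg}
\bE\big(v^-(r)-yH\big)^+\leq H\varpi y^{1-p}\leq H\varpi/y .
\end{equation}

{\bf Case (a).} By Lemma~\ref{lem:B}, $\T$ has a fundamental cell of diameter at most $CL/(tS)\leq CD/S$. Let $\langle\cdot\rangle$ denote the average over $\T$ and over time, with the weight $\int\varphi_\ell(\tau_0-\tau,y)dy$. Comparing $\varphi_\ell$ with its mean on each cell, we find $|F-\langle f(U)\rangle|\leq C_\ell D/S$. By \eqref{wlog}, this is at most $\eta$.

Suppose that $F\geq1-\eta$. Then $\langle\one_{v>H}\rangle\geq1-2\eta$. Since $v$ has zero spatial mean, we get $\langle v^-\rangle=\langle v^+\rangle\geq H/2$, while $\langle\one_{v<0}\rangle\leq2\eta$. With $y=1/(8\eta)$, it follows that $\langle(v^--yH)^+\rangle\geq H/4$. By \eqref{neg}, this event has probability at most $32\eta\varpi\leq\eps\varpi$. This proves \eqref{low}.
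\medskip

{\bf Cases (b) and (c). Step 1: the mean of $F$.} We claim that $\bP(v(r)\leq H)\geq\eps/16$ for $r\in I$. We may assume that $\bP(v(r)>H)\geq1/2$. Then $\bE v^-(r)=\bE v^+(r)\geq H/2$. By \eqref{neg} with $y=4/\eps$ and by \eqref{wlog},
$$
H/2\leq yH\,\bP(v(r)<0)+H/4,
$$
and the claim follows. Since $u=z_\lambda$ is homogeneous, $\E f(U(\tau,y))$ does not depend on $y$. Therefore
\begin{equation}\label{meanF}
\E F\leq1-\eps/16=1-6\eta .
\end{equation}

{\bf Step 2: averages of the covariance.} Let $\mathcal E\subset\R^N$ be an ellipsoid which has $d$ semi-axes of length at least $\rho$, where $d>\gamma$. We view $Q$ as a periodic function on $\R^N$. Then
\begin{equation}\label{ellipsoid}
\frac1{|\mathcal E|}\int_{\mathcal E}|Q|\,dx\leq C\min(\rho,L)^{-\gamma}.
\end{equation}
To see this, enclose $\mathcal E$ in a box of comparable volume and slice the box parallel to these $d$ axes. Cover each slice by $d$-dimensional cubes of side $\rho'=\min(\rho,L)$, of comparable total measure. On each cube, $|Q(x)|$ is bounded by a sum of at most $C$ terms $D_0|x-x_i|^{-\gamma}$, with $x_i\in L\Z^N$. Each of these has an average at most $C(\rho')^{-\gamma}$, because $\gamma<d$.

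We apply \eqref{ellipsoid} to the image under $tB$ of a ball of radius at least $1$, with an arbitrary centre. By Lemma~\ref{lem:B} and since $S\geq D$, we can take $(d,\rho)=(N,ctD)$ in case (b) and $(d,\rho)=(1,ctD^m)$ in case (c). In both cases, the hypothesis and $s\leq Kt$ give
\begin{equation}\label{Qavg}
\frac{s}{|\mathcal E|}\int_{\mathcal E}|Q|\,dx\leq CK^{1-k_0}D^2 .
\end{equation}

{\bf Step 3: dependence of $F$ on the noise.} We work with the approximation \eqref{parab}, for $k\geq|\lambda|+H$, and denote by $U_k,F_k,\mathcal A_k$ the corresponding objects. The variable $\tau$ now ranges over $(\tau_*,1)$, where $\tau_*=1-s/t\geq1-K$ corresponds to the initial time. Let $M=M_0K$, where $M_0\geq4$ will depend on $\eps$. For each $\xi$, we have $\mathcal A_k'(\xi)=b(\xi')$ for some $|\xi'|\leq|\xi|$. Hence
\begin{equation}\label{speed}
|\mathcal A_k(\xi)-\mathcal A_k(\tilde\xi)|\leq V|\xi-\tilde\xi|+C\Theta(\xi)+C\Theta(\tilde\xi),
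\end{equation}
with $V=CM^m$ and $\Theta(\xi)=((2|\xi|-M)^+)^{m+1}$.

Let $\tilde U_k,\tilde F_k$ be obtained by replacing $W$ with $W+\sum_lg_l\int_0^\cdot h_l\,dr$, and set $\|h\|^2=\sum_l\int_0^sh_l^2dr$. The equation for $\tilde U_k$ has the additional source $\Psi$, which is $(t/H)\sum_lh_lg_l$ written in the variables $(\tau,y)$. Let $\theta$ be smooth, non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
$$
\chi(\tau,y)=\theta\big(|y-y_0|-V(1-\tau)\big),\qquad y\in\R^N.
$$
Then $\partial_\tau\chi=-V|\nabla\chi|$. The function $\chi(\tau)$ is supported in the ball $\mathcal B$ of centre $y_0$ and radius $2+VK\leq CKM^m$. We test the Kato inequality for $|U_k-\tilde U_k|$ on $\R^N$ against $\chi$. By \eqref{speed}, for all $\tau\leq1$,
\begin{equation}\label{weighted}
\int\chi|U_k-\tilde U_k|(\tau)\,dy\leq\int_{\tau_*}^1\int_{\mathcal B}|\Psi|+C(\mathcal T_k+\tilde{\mathcal T}_k),
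\end{equation}
where
$$
\mathcal T_k=\int_{\tau_*}^1\int_{\mathcal B}\big(\Theta(U_k)+c_k|U_k|\big),
$$
and $\tilde{\mathcal T}_k$ is defined in the same way. The constant $c_k$ accounts for the viscous term. It tends to $0$ when $k\to\infty$, the other parameters being fixed.

For any $\sigma$ with $|\sigma|\leq1$, the Cauchy--Schwarz inequality gives
$$
\Big|\int_{\mathcal E}\sigma\sum_lh_lg_l\,dx\Big|^2\leq\Big(\sum_lh_l^2\Big)\int_{\mathcal E}\int_{\mathcal E}|Q(x-x')|\,dx\,dx' .
$$
We take for $\mathcal E$ the image of $\mathcal B$ in the variable $x$, and for $\sigma$ the sign of $\sum_lh_lg_l$. Integrating in time and using \eqref{Qavg}, we get
$$
\int_{\tau_*}^1\int_{\mathcal B}|\Psi|\leq C|\mathcal B|K^{(1-k_0)/2}\frac DH\|h\|\leq CM_0^{mN}\frac DS\|h\| ,
$$
by the choice of $k_0$. Since $f$ is $1$-Lipschitz, \eqref{weighted} yields
\begin{equation}\label{lip}
|F_k-\tilde F_k|\leq C_\ell M_0^{mN}\frac DS\|h\|+C_\ell(\mathcal T_k+\tilde{\mathcal T}_k),
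\end{equation}
where $C_\ell$ does not depend on $M_0$.
\medskip

{\bf Step 4: concentration.} By \eqref{tail} and \eqref{S}, $\bP(|U(\tau)|>y)\leq C\varpi y^{-p}$ for $y\geq2$. By homogeneity and the choice of $p$,
$$
\lim_{k\to\infty}\E\mathcal T_k\leq CK(KM^m)^NM^{m+1-p}\varpi\leq C\varpi/M_0 .
$$
Let $\mathcal G=\{C_\ell\mathcal T_k\leq\eta/2\}$. We fix $M_0$, depending on $\eps$, so that $\P(\mathcal G^c)\leq\eps\eta\varpi/2$ for $k$ large. (We may assume $X>0$.) By \eqref{wlog}, this probability is also at most $\eta/2$.

Since $F_k\to F$ in $L^1(\Omega)$, \eqref{meanF} gives $\E F_k\leq1-5\eta$ for $k$ large. As $F_k\geq0$, it follows that $\P(F_k\leq1-4\eta)\geq\eta$. Consider the sets of paths
$$
\Omega_1=\{F_k\leq1-4\eta\}\cap\mathcal G,\qquad\Omega_2=\{F_k\geq1-2\eta\}\cap\mathcal G .
$$
We have $\P(\Omega_1)\geq\eta/2$. By \eqref{lip}, the Cameron--Martin distance between $\Omega_1$ and $\Omega_2$ is at least $c_\eps S/D$.

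Borell's inequality \cite{Borell} states that the enlargement of $\Omega_1$ by the Cameron--Martin ball of radius $R$ has probability at least $\Phi(\Phi^{-1}(\P(\Omega_1))+R)$, where $\Phi$ is the standard normal distribution function. Hence
$$
\P(\Omega_2)\leq C_\eps\exp\big(-c_\eps(S/D)^2\big)\leq C_\eps(D/S)^p .
$$
Thus $\P(F_k\geq1-2\eta)\leq\eps\varpi+C_\eps(D/S)^p$. Letting $k\to\infty$ gives \eqref{low}.

\subsection{Conclusion and proof of the bounds in Theorem~\ref{th:main}}\label{sec:concl}

{\bf End of the proof of Proposition~\ref{prop:step}.} We integrate \eqref{goodlambda} with respect to the level, from $H$ to $\infty$. By \eqref{S},
$$
\frac1{|J|}\int_J\bE\big(u(r)-\lambda-2H\big)^+dr\leq H\,\frac{C\eps X^p+C_\eps D^p}{S(\lambda,H)^p}.
$$
For $r\in J$, let $z$ be the solution started at time $r$ from $\mu=\lambda+2H$. By Lemma~\ref{lem:kato}, and since $s-r\leq t$,
\begin{align*}
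\bE\big(u(s)-\lambda-4H\big)^+&\leq\bE\big(u(s)-z(s)\big)^++\bE\big(z(s)-\mu-2H\big)^+\\
&\leq\bE\big(u(r)-\mu\big)^++CH\big(D/S(\lambda,H)\big)^p .
\end{align*}
We average over $r\in J$ and use $S(\lambda,H)\geq4^{-m-1}S(\lambda,4H)$. Since $H$ is arbitrary, and the lower tail obeys the same bound, we obtain
$$
[u(s)]_\lambda^p\leq C\eps X^p+C_\eps D^p .
$$
Choosing $\eps$ such that $C\eps\leq2^{-p}$ gives \eqref{contract}. \qed
\medskip

It remains to iterate \eqref{step}.
\medskip

{\bf Proof of \eqref{smallbound}.} Take $j=m$ and $\alpha=\frac{1-\gamma}{2+\gamma}$. Define $K$ and $\Lambda$ by $K^\alpha=C_0$ and $\Lambda^{2+\gamma}=K^{k_0}$. For $D=\Lambda t^\alpha$, the inequality in (b) holds for every $t>0$. Hence $\delta(t)\leq\Lambda t^\alpha$ implies $\delta(Kt)\leq\Lambda(Kt)^\alpha$. As $\alpha<1/2$, \eqref{start} shows that $\delta(t)\leq\Lambda t^\alpha$ for all sufficiently small $t$. This inequality therefore holds for all $t$. Note that $\Lambda$ does not depend on $Q(0)$.

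We then apply case (a) at the time $t$ defined by $\Lambda t^{1+\alpha}=L$, with an arbitrary $K$. Altogether,
\begin{equation}\label{deltam}
\delta(t)\leq C\min\Big(t^{\frac{1-\gamma}{2+\gamma}},L^{\frac{1-\gamma}3}\Big),\qquad t\geq0 .
\end{equation}
The bound \eqref{smallbound} follows by \eqref{moments}.
\medskip

{\bf Proof of \eqref{logbound}.} Take $j=m$. The conditions $(Q_\gamma)$ and $(Q_{\gamma'})$ imply all the intermediate ones, so we may assume $1<\gamma'<2\leq N$. Set $\vartheta=(\gamma'-1)/k_0$. If $t\geq1$ and $D\geq1$, the inequality in (b) holds with the exponent $\gamma'$ and $K=t^\vartheta$. Hence
$$
\delta(t^{1+\vartheta})\leq C_0\max(1,\delta(t)),\qquad t\geq1 .
$$
By \eqref{deltam}, $\delta(2)\leq C$. By induction,
$$
\delta(t)\leq C(\log t)^\kappa\quad\text{for }t\geq2,\qquad\kappa=\frac{\log C_0}{\log(1+\vartheta)} .
$$
Case (a), applied at $t=\max(L,2)$, then gives $\delta(\infty)\leq C(\log(2+L))^\kappa$. We conclude by \eqref{moments}.
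\medskip

{\bf Proof of \eqref{powerbound}.} Take $j=0$, $\alpha=\frac{1-\gamma}{2+m\gamma}$, $K^\alpha=C_0$ and $\Lambda^2=K^{k_0}$. Let $D=\Lambda t^\alpha$. If $t^{1+m\alpha}\leq L$, then
$$
t\min(tD^m,L)^{-\gamma}\leq t^{1-\gamma(1+m\alpha)}=t^{2\alpha},
$$
so the inequality in (c) holds. The same induction as for \eqref{deltam} gives $\delta(t)\leq\Lambda t^\alpha$ whenever $t^{1+m\alpha}\leq L$. This covers the range $1\leq t\leq L^{1/(m+1)}$. \qed

\section{Invariant measure, limits of the noise}\label{sec:inv}

In this section $j=m$.

\subsection{Tightness}

\begin{proposition}\label{prop:tight}
Assume $(Q_\gamma)$ with $\gamma\in(0,1)$. Let $u$ be a solution such that $\|u(s)\|_2\leq C_1$ for $0\leq s\leq T+2$. Let $\eps_0>0$. There exist $\Lambda$, depending only on $\eps_0,C_1,A,\gamma,D_0$, and a random function $\tilde u$, bounded by $\Lambda$ and $\Lambda$-Lipschitz in $(t,x)$, such that
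$$
\int_s^{s+1}\bE|u(r)-\tilde u(r)|\,dr\leq\eps_0,\qquad0\leq s\leq T .
$$
\end{proposition}

{\bf Proof:} Let $H\geq2$, and let $u^H$ be the truncation of $u$ at the levels $\pm H/2$, extended by $0$ to negative times. We have $\bE|u-u^H|\leq C/H$. We use the change of variables \eqref{change} with $-3H/2$ in place of $\lambda$, on a time interval of length $t\leq1/H$. Then $Hf(U)-H/2$ is $u^H$ in the new variables.

We apply Lemma~\ref{lem:avg} with $\eps=\eta=H^{-2}$, and with the $Z_i$ of Section~\ref{sec:high}. We have $\E\max_i\|\nu_i\|\leq\bE\,U(0)^+\leq C$. By \eqref{Y}, the last term of the lemma has an expectation at most $C_H\delta(t)^p$. By \eqref{deltam}, we can fix $t$, depending on $H$, so that this is at most $H^{-2}$.

In the original variables, we obtain a smooth, compactly supported probability density $\phi$, independent of $L$, of $Q$ and of the position of the time interval, such that
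$$
\frac1{|J|}\int_J\bE|u^H-\phi*u^H|\,dr\leq C/H .
$$
Here $J$ is any interval of length $t/2$ contained in $[t/4,T+3/2]$. The times in $[0,t/4]$ contribute at most $Ct\leq C/H$. We take $\tilde u=\phi*u^H$, with $H$ large. \qed

\subsection{Invariant measure: end of the proof of Theorem~\ref{th:main}}

By \eqref{deltam}, the moments of $z_\lambda$ are bounded uniformly in time. By Proposition~\ref{prop:tight} and the Arzel\`a--Ascoli theorem, the time averages of the laws of $z_\lambda(s)$ are tight in $L^1(\T_L)$. The Krylov--Bogoliubov theorem gives an invariant measure on the functions of mean $\lambda$.

Let now $u$ be a solution with a bounded datum of mean $\lambda$. Take $D>\delta(\infty)$ and $t=L/D$. By \eqref{ito}, $[u(s)]_\lambda$ is locally bounded in $s$. Case (a) of Proposition~\ref{prop:step} gives
$$
[u(s)]_\lambda\leq\tfrac12\sup_{s-t\leq r\leq s}[u(r)]_\lambda+\tfrac12C_0D,\qquad s\geq t.
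$$
Hence $[u(s)]_\lambda$ is bounded, and $\limsup_{s\to\infty}[u(s)]_\lambda\leq C_0\delta(\infty)$. By \eqref{moments}, for every $R>0$,
\begin{equation}\label{limsup}
\limsup_{s\to\infty}\bE\min(|u(s)-\lambda|,R)^q\leq C\max\big(\delta(\infty),\delta(\infty)^{1/(m+1)}\big)^q .
\end{equation}
By density and by the $L^1$-contraction, \eqref{limsup} holds for all data of mean $\lambda$ in $L^1(\T_L)$. We integrate it against any invariant measure on these functions, use Fatou's lemma, and let $R\to\infty$. The bounds on $\delta(\infty)$ from Section~\ref{sec:concl} give the result. \qed

\subsection{Rough noise and whole space: proof of Theorem~\ref{th:limit}}\label{sec:limit}

Let $(\varrho_n)$ be a standard sequence of even mollifiers. On $\T_1$, we set $Q_n=Q*\varrho_n*\varrho_n$. On $\R^N$, we fix a smooth positive definite function $\theta_0$, supported in the ball of radius $1/2$, with $\theta_0(0)=1$. We periodize $(Q*\varrho_n*\varrho_n)\,\theta_0(\cdot/n)$ on $\T_n$ and subtract its mean to obtain $Q_n$.

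In both cases, $Q_n$ is a smooth covariance with zero integral, and $Q_n\to Q$ in the sense of distributions. Any condition $(Q_\gamma)$ with $\gamma<N$ is preserved, up to a constant independent of $n$. Indeed, mollification has this property, and the subtracted mean is $O(n^{-\gamma})$.

Let $(u_n,W_n)$ be the solutions considered in the theorem. By Theorem~\ref{th:main}, all the moments of $u_n$ are bounded on bounded time intervals, uniformly in $n$. Proposition~\ref{prop:tight} shows that $(u_n)$ is tight in $L^1_{\rm loc}$. On $\R^N$ we use here the homogeneity of $u_n$, which turns averages over $\T_n$ into averages over any fixed ball. By the moment bounds, $(u_n)$ is then tight in every $L^q_{\rm loc}$.

The Gaussian processes $W_n$ converge in law to $W$, as continuous processes with values in distributions. Along a subsequence, $(u_n,W_n)$ converges in law. Since $A$ is a polynomial, the weak form of \eqref{SCL} passes to the limit. So do stationarity, homogeneity and the independence of the future increments of the noise. The bounds follow from Fatou's lemma. \qed

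\subsection{Deterministic limit: proof of Theorem~\ref{th:det}}

If $u$ solves \eqref{SCL} on $\T_1$ with covariance $Q_n$, then $u(t/L,x/L)$ solves \eqref{SCL} on $\T_L$ with covariance $L^{-1}Q_n(x/L)$. For $L=\eps_n^{1/(1-\gamma)}$, this covariance satisfies $(Q_\gamma)$ with $D_0=1$. Let $z^n_\mu$ be the solution starting from $\mu$. By \eqref{smallbound},
\begin{equation}\label{zn}
\sup_{t\geq0}\|z^n_\mu(t)-\mu\|_q\to0\qquad\text{for all }\mu\in\R,\ q<\infty .
\end{equation}
Let $R=\|u_0\|_{L^\infty}$. By comparison, $z^n_{-R}\leq u_n\leq z^n_R$. Along a subsequence, the laws of $u_n(t,x)$ therefore converge to a Young measure $\pi_{t,x}$ supported in $[-R,R]$.

We apply Lemma~\ref{lem:kato} to $(u_n,z^n_\mu)$ and to $(z^n_\mu,u_n)$, take the expectation and use \eqref{zn}. For all $\mu\in\R$ and all test functions $\phi\geq0$, we get
\begin{multline*}
\iiint\Big(|\xi-\mu|\partial_t\phi+{\rm sgn}(\xi-\mu)(A(\xi)-A(\mu))\cdot\nabla\phi\Big)d\pi_{t,x}(\xi)\,dx\,dt\\
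+\int|u_0-\mu|\phi(0)\,dx\geq0 .
\end{multline*}
A compactly supported Young measure which satisfies these inequalities is the Dirac mass at the entropy solution (DiPerna \cite{DiPerna}; see \cite{EGH} for this formulation). Thus $u_n$ converges in measure to the entropy solution. The moment bounds give the convergence in $L^q$. \qed

\subsection{Optimality}\label{sec:opt}

Let $\phi_\rho$ be a standard mollifier in $x$ at scale $\rho$, and set
$$
\mathcal V(\rho)=\iint Q(x-y)\phi_\rho(x)\phi_\rho(y)\,dx\,dy,\qquad d(t)=\sup_{s\leq t}\|z_\lambda(s)-\lambda\|_{m+1}.
$$
We test \eqref{SCL} against $\phi_\rho$ on $[0,t]$. The noise term is a centred Gaussian variable of variance $t\mathcal V(\rho)$. We take the expectation of its absolute value and use homogeneity:
\begin{equation}\label{lower}
\sqrt{t\mathcal V(\rho)}\leq C\,d(t)+C\,\frac t\rho\big(d(t)+d(t)^{m+1}\big).
\end{equation}

{\bf Large scales.} Let $\gamma\in(0,1)$, and let $Q$ be obtained from the covariance $(1+|x|^2)^{-\gamma/2}$ as in Section~\ref{sec:limit}. Then $\mathcal V(\rho)\geq c\rho^{-\gamma}$ for $1\leq\rho\leq cL$. Let $\alpha=\frac{1-\gamma}{2+m\gamma}$, $t\geq1$ and $\rho=t^{1+m\alpha}\leq cL$. Dividing \eqref{lower} by $t^\alpha$, we get
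$$
c\leq t^{-\alpha}d(t)+\big(t^{-\alpha}d(t)\big)^{m+1}.
$$
Thus $d(t)\geq ct^\alpha$, and the exponent in \eqref{powerbound} is exact.
\medskip

{\bf Small scales.} With $t=\rho\leq1$, \eqref{lower} shows that a bound on $d(1)$ implies a bound on $\sup_{\rho\leq1}\rho\mathcal V(\rho)$. This supremum diverges along the regularizations of any covariance such that $\mathcal V(\rho)\geq c\rho^{-\gamma}$ for small $\rho$, with $\gamma>1$. In that case $d(1)$ diverges too.

\begin{appendix}
\section{Averaging with approximate levels}\label{app}

We prove Lemma~\ref{lem:avg}. Let
$$
E=\{U>-\tfrac12\},\qquad\mathcal Y=\iint(1+Y)^{2m+2}\one_{Y>1/n}.
$$
Constants depend on $m$ and $N$, and on $n$ only when indicated. Norms are taken on $\R\times\T$.
\medskip

{\bf Step 1: the layers.} For $1\leq i\leq n$, set $b_i=b(i/n)$ and
$$
w_i=\int_{Z_{i-1}}^{Z_i}\one_{\xi<U}\,d\xi,\qquad e_i=\int_{Z_{i-1}}^{Z_i}(b(\xi)-b_i)\one_{\xi<U}\,d\xi .
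$$
Since $w_i=(U-Z_{i-1})^+-(U-Z_i)^+$, we have
\begin{equation}\label{layer}
(\partial_\tau+b_i\cdot\nabla)w_i=-\div\,e_i+\nu_i-\nu_{i-1}.
\end{equation}
Let $e_0=f(U)-\sum_iw_i$. Where $Y\leq1/n$, the functions $w_i,e_i,e_0$ vanish outside $E$, and
$$
|w_i|\leq3/n,\qquad|e_i|\leq C/n^2,\qquad|e_0|\leq2/n .
$$
Elsewhere, they are bounded by $C(1+Y)^{m+1}$. Therefore, for $1\leq i\leq n$,
\begin{equation}\label{norms}
\begin{gathered}
\|w_i\|_{L^2}^2+\|e_0\|_{L^2}^2\leq Cn^{-2}|E|+C\mathcal Y,\qquad\|e_i\|_{L^2}^2\leq Cn^{-4}|E|+C\mathcal Y,\\
\|w_i\|_{L^1}\leq|E|+C\mathcal Y .
\end{gathered}
\end{equation}

{\bf Step 2: decomposition.} Let $\chi\in C_c^\infty(0,1)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on $[\frac18,\frac78]$. Let $\psi\in C_c^\infty(-2,2)$ satisfy $0\leq\psi\leq1$ and $\psi=1$ on $[-1,1]$. We denote by $\zeta=(\zeta_0,\zeta')$ the Fourier variable dual to $(\tau,y)$, and set
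$$
\sigma_i(\zeta)=\zeta_0+b_i\cdot\zeta',\qquad\psi_i(\zeta)=\psi\big(\sqrt n\,\sigma_i(\zeta)/|\zeta|\big),\qquad\Gamma(\zeta)=1-\hat\varphi(\ell\zeta).
$$
By \eqref{layer}, $\chi f(U)-\varphi_\ell*(\chi f(U))=R_0+R_1+R_2+R_3$, where
\begin{gather*}
\hat R_0=\Gamma\,\widehat{\chi e_0},\qquad
\hat R_1=\Gamma\sum_{i=1}^n\psi_i\,\widehat{\chi w_i},\qquad
\hat R_2=-\Gamma\sum_{i=1}^n\frac{1-\psi_i}{\sigma_i}\,\zeta'\cdot\widehat{\chi e_i},\\
\hat R_3=\Gamma\sum_{i=1}^n\frac{1-\psi_i}{\mathrm i\sigma_i}\,\big(\chi(\nu_i-\nu_{i-1})+\chi'w_i\big)^{\wedge}.
\end{gather*}

{\bf Step 3: estimate of $R_0$, $R_1$ and $R_2$.} Since $b$ is normalized, the coefficients of the polynomial $P(\xi)=\zeta_0+b(\xi)\cdot\zeta'$ form a vector of norm $|\zeta|$. Thus $\sup_{[0,1]}|P|\geq c|\zeta|$. By the Remez inequality, the set
$$
\{\xi\in[0,1]\,;\ |P(\xi)|\leq2|\zeta|/\sqrt n\}
$$
has measure at most $Cn^{-1/(2m)}$. It has at most $m+1$ connected components. Hence, for each $\zeta\neq0$, at most $Cn^{1-1/(2m)}$ of the numbers $\psi_i(\zeta)$ are non-zero. By the Cauchy--Schwarz inequality and Plancherel's theorem,
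$$
\|R_1\|_{L^2}^2\leq Cn^{1-1/(2m)}\sum_{i=1}^n\|w_i\|_{L^2}^2 .
$$
On the support of $1-\psi_i$ we have $|\zeta'|\leq\sqrt n\,|\sigma_i|$, so that
$$
\|R_2\|_{L^2}^2\leq Cn^2\sum_{i=1}^n\|e_i\|_{L^2}^2 .
$$
With \eqref{norms}, we obtain
\begin{equation}\label{L2}
\|R_0+R_1+R_2\|_{L^2}^2\leq Cn^{-1/(2m)}|E|+C_n\mathcal Y .
\end{equation}

{\bf Step 4: estimate of $R_3$.} The multiplier $\Gamma(1-\psi_i)/\sigma_i$ equals $\ell\,\mathfrak m_i(\ell\zeta)$, where $\mathfrak m_i=(1-\hat\varphi)(1-\psi_i)/\sigma_i$. Since $\varphi$ is even, $1-\hat\varphi$ vanishes to second order at the origin. Hence, for every multi-index $\alpha$,
$$
|\partial^\alpha\mathfrak m_i(\zeta)|\leq C_{n,\alpha}\min(|\zeta|,|\zeta|^{-1})\,|\zeta|^{-|\alpha|}.
$$
In a smooth dyadic decomposition, the piece of $\mathfrak m_i$ located at $|\zeta|\sim2^k$, $k\in\Z$, is therefore the Fourier transform of a function of norm at most $C_n2^{-|k|}$ in $L^1(\R^{1+N})$. Summing over $k$, we see that our multiplier acts by convolution with a kernel of $L^1$ norm at most $C_n\ell$. Periodization does not increase this norm. By \eqref{norms},
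\begin{equation}\label{L1}
\|R_3\|_{L^1}\leq C_n\ell\big(\max_i\|\nu_i\|+|E|+\mathcal Y\big).
\end{equation}

{\bf Step 5: conclusion.} If $\ell<1/8$ and $\frac14<\tau<\frac34$, then $f(U)-\varphi_\ell*f(U)$ equals $R_0+R_1+R_2+R_3$. By \eqref{L2}, \eqref{L1} and Markov's inequality, the set to be estimated has measure at most
$$
\frac4{\eta^2}\Big(Cn^{-1/(2m)}|E|+C_n\mathcal Y\Big)+\frac2\eta C_n\ell\Big(\max_i\|\nu_i\|+|E|+\mathcal Y\Big).
$$
We choose first $n$ large, then $\ell$ small. \qed
\end{appendix}

\end{document}
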